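\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[algo2e,linesnumbered,vlined,ruled,norelsize]{algorithm2e}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\FF{\mathbb F}
\newcommand\KK{\mathbb K}
\newcommand\NN{\mathbb N}
\newcommand\I{\mathcal I}
\DeclareMathOperator\ev{ev}

\title{The cost of square roots in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic $0$, a polynomial of bounded degree is never much harder to
compute than one of its powers. We prove that this fails in every positive
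characteristic, for unrestricted arithmetic circuits whose cost is the number
of nonscalar multiplications. In characteristic $2$, the square of any cubic
form in $n$ variables can be computed with $O(n^{1.793})$ multiplications,
whereas almost all cubic forms require $\Omega(n^2)$.

The construction also applies to bilinear maps over finite fields. Every
bilinear map $\FF_2^n\times\FF_2^n\to\FF_2^n$ can be evaluated with
$O(n^{1.793})$ AND gates, although almost all of them have tensor rank at
least $n^2/3$. There is a polynomial gap over each finite field. Thus
Strassen's theorem on the optimality of quadratic circuits holds over no
finite field. This settles a problem left open by Mirwald and Schnorr and
stated by Boyar and Find.
\end{abstract}

\maketitle

\section{Introduction}

Let $\FF$ be a field. The \emph{nonscalar complexity} $L(P)$ of a polynomial
$P\in\FF[x_1,\dots,x_n]$ is the least number of multiplications needed to
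compute $P$ from the variables and the constants, when $\FF$-linear
combinations are free. No restriction is put on the depth of the computation
or on the degrees of its intermediate results. The corresponding measure for
Boolean functions is the number of AND gates in a circuit made of AND, XOR
and NOT gates.

Two classical theorems state that little can be gained by going through high
degrees. Kaltofen~\cite{Kal86} proved that in characteristic $0$, a circuit
for a power $P^e$ can be turned into a circuit for $P$, its cost being
multiplied by a factor that only depends on $\deg P$ (see also~\cite{Bur04}).
Strassen~\cite{Str73} proved that over an infinite field, a system of
quadratic forms always has an optimal circuit that is \emph{quadratic}, that
is, which only multiplies affine functions of the inputs
(see~\cite[Proposition~14.1]{BCS97}). The latter theorem is the reason why the
complexity of bilinear maps is studied through tensor rank. Each of the two
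theorems leaves a case open.

The first case is that of $p$-th powers in characteristic $p$. Squares are
known to be special for symmetric determinants. In characteristic $2$, every
square has a symmetric determinantal representation~\cite{GKKP11}, while
Grenet, Monteil and Thomass\'e~\cite{GMT13} showed that $xy+z$ has none. For
general circuits, the factorization theorems~\cite{Kal89,BKRRSS25} only return
a power $P^{p^k}$ of the desired factor. Andrews~\cite{And20} extracts $p$-th
roots with an overhead exponential in the number of variables, and points out
that the relation between the complexities of $P$ and $P^p$ is an open
problem. To our knowledge, it was not known whether they can differ by more
than a constant factor.

The second case is that of finite fields, where a circuit may compute the
right function without computing the right polynomial. Mirwald and
Schnorr~\cite{MS92} proved that quadratic circuits remain optimal over $\FF_2$
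for one or two quadratic forms. The general problem, over $\FF_2$ and over the
other finite fields, is stated by Boyar and Find~\cite[Section~4]{BF18}. It is
still recorded as open in the recent work of Morse~\cite{Mor26}, which treats
the product of two polynomials with four terms. For a different measure, the
total number of gates, nonlinear gates have very recently been shown to save a
constant factor in the computation of some linear maps~\cite{NL26}.

We prove that both theorems fail in the cases they left open, and that they
fail by a power of $n$. To each prime $p$ we attach an explicit constant
$\delta_p>0$, with
\[2-\delta_2=\log_4 12=1.7924\dots\]
In characteristic $p$, every cubic form $P$ satisfies
$L(P^p)=O(n^{2-\delta_p})$, and almost every cubic form with coefficients in
$\{0,1\}$ satisfies $L(P)=\Omega(n^2)$. A gap of $n^{\delta_p}$ also occurs in
each larger odd degree (Theorem~\ref{thm:gap}). Over a fixed finite field
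$\FF$ of characteristic $p$, every bilinear map $\FF^n\times\FF^n\to\FF^n$ can
be evaluated with $O(n^{2-\delta_p})$ multiplications, whereas quadratic
circuits need at least $n^2/6$ of them for almost every such map
(Theorem~\ref{thm:bilinear} and Corollary~\ref{cor:strassen}).

The phenomenon can be seen on a small example. In characteristic $2$, for any
constants $c_0,\dots,c_3$,
\begin{multline*}
\begin{pmatrix}x_0y_0 & x_0y_1+x_1y_0 & x_1y_1\end{pmatrix}
\begin{pmatrix}c_0&c_1\\c_1&c_2\\c_2&c_3\end{pmatrix}
\begin{pmatrix}x_0\\x_1\end{pmatrix}\\
=c_0x_0^2y_0+c_1x_0^2y_1+c_2x_1^2y_0+c_3x_1^2y_1.
\end{multline*}
The terms in $x_0x_1$ come in equal pairs and disappear. The same kind of
cancellation makes the off-diagonal entries of a symmetric determinant appear
only through their squares in~\cite{GMT13}. Here it gives access to four
arbitrary coefficients although the row vector contains only three bilinear
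forms. We use a tensor power of this identity on each side of a large matrix.

The tools are elementary and have a long history. Placing all the coefficients
in a matrix between two precomputed vectors is the idea of Paterson and
Stockmeyer~\cite{PS73}. The Frobenius endomorphism was combined with a
Kronecker substitution by Umans~\cite{Uma08}, for multipoint evaluation. Our
lower bounds are counting arguments of a standard kind. The new ingredient is
the identity of Proposition~\ref{prop:identity}.

Note that we count nonscalar multiplications only, and that our hard
polynomials are not explicit. The gap we obtain is polynomial, so it does not
decide whether the class $\mathsf{VP}$ is closed under $p$-th roots.

\vspace{1em}
\textbf{Organization.}
Section~\ref{sec:background} fixes the model and recalls two standard lemmas.
The upper bound for $p$-th powers is proved in Section~\ref{sec:powers}, and
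the lower bound for their roots in Section~\ref{sec:obstructions}.
Section~\ref{sec:finite} treats bilinear maps over finite fields, and gives a
consequence for quantum circuits. In Section~\ref{sec:free}, we determine over
an arbitrary field the exponents for which roots can be extracted with a
constant overhead. Open questions are collected in
Section~\ref{sec:conclusion}.

\section{Algebraic background}\label{sec:background}

The homogeneous component of degree $k$ of a polynomial or a power series $P$
is denoted by $P^{(k)}$. For a tuple $x=(x_1,\dots,x_n)$, we write $x^{[p]}$
for $(x_1^p,\dots,x_n^p)$. The constants hidden in $O(\cdot)$ and
$\Omega(\cdot)$ may depend on the characteristic and on the degree, and on
nothing else.

\subsection{Circuits and multiplications}

\begin{definition}\label{def:circuit}
A \emph{circuit} over $\FF$ with inputs $x_1,\dots,x_n$ and with $s$
\emph{multiplications} is a sequence of polynomials $h_j=u_jv_j$,
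$1\le j\le s$, where $u_j$ and $v_j$ belong to the vector space
\[V_{j-1}=\operatorname{span}_\FF(1,x_1,\dots,x_n,h_1,\dots,h_{j-1}).\]
The circuit \emph{computes} the elements of $V_s$. It is \emph{quadratic} if
all the $u_j$ and $v_j$ belong to $V_0$. It \emph{evaluates} a map
$\Phi\colon\FF^n\to\FF^k$ if each coordinate of $\Phi$ agrees on $\FF^n$ with
some element of $V_s$.
\end{definition}

Thus $L(P)$ is the least number of multiplications of a circuit that computes
$P$. In a \emph{circuit with divisions}, we also allow steps $h_j=u_j/v_j$
with $v_j\ne0$, and they are counted as multiplications. An invertible affine
change of the variables preserves $V_0$, hence it costs nothing.

\begin{lemma}\label{lem:extension}
Let $\KK/\FF$ be an extension of degree $k$. If some polynomials with
coefficients in $\FF$ are computed by a circuit over $\KK$ with $s$
multiplications, then they are computed by a circuit over $\FF$ with at most
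$k^2s$ multiplications.
\end{lemma}

\begin{proof}
Fix a basis of $\KK$ over $\FF$ whose first element is $1$. Each element of
$\KK[x]$ has $k$ coordinates in $\FF[x]$. A $\KK$-linear combination acts
$\FF$-linearly on the coordinates. The coordinates of $uv$ are linear
combinations of the $k^2$ products of a coordinate of $u$ by a coordinate of
$v$. Finally, an element of $\FF[x]$ is its own first coordinate.
\end{proof}

\subsection{Interpolation}

Let $t=(t_1,\dots,t_r)$ be auxiliary variables. For $D\in\NN^r$, let
$\KK[t]_D$ be the space of polynomials of degree at most $D_i$ in $t_i$ for
each $i$. Its dimension is $\prod_i(D_i+1)$. The next lemma is the usual
multiplication by evaluation and interpolation.

\begin{lemma}\label{lem:interpolation}
Let $D\in\NN^r$, and suppose that $\KK$ has at least $\max_iD_i$ elements.
There exist a set $\Sigma$ of cardinality $\prod_i(D_i+1)$, polynomials
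$e_\sigma\in\KK[t]_D$ for $\sigma\in\Sigma$, and linear forms
$\ev_{\sigma,E}$ on $\KK[t]_E$ for $\sigma\in\Sigma$ and $E\in\NN^r$, such that
\[F_1\dotsm F_k=\sum_{\sigma\in\Sigma}
\ev_{\sigma,E^1}(F_1)\dotsm\ev_{\sigma,E^k}(F_k)\,e_\sigma\]
whenever $E^1+\dots+E^k=D$ and $F_j\in\KK[t]_{E^j}$. The identity remains true
if the coefficients of the $F_j$ are taken in a commutative $\KK$-algebra.
\end{lemma}

\begin{proof}
Suppose first that $r=1$. Let $\Sigma$ consist of $D+1$ elements of
$\KK\cup\{\infty\}$. Let $\ev_{\sigma,E}(F)=F(\sigma)$ for $\sigma\in\KK$, and
let $\ev_{\infty,E}(F)$ be the coefficient of $t^E$ in $F$. In both cases,
$\ev_{\sigma,D}(F_1\dotsm F_k)=\prod_j\ev_{\sigma,E^j}(F_j)$. An element of
$\KK[t]_D$ on which all the $\ev_{\sigma,D}$ vanish either has $D+1$ roots, or
has $D$ roots and degree less than $D$. It is therefore zero. Hence the
$\ev_{\sigma,D}$ form a basis of the dual of $\KK[t]_D$, and we take for
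$(e_\sigma)$ the dual basis.

In general, apply this to each variable and let
$\Sigma=\Sigma_1\times\dots\times\Sigma_r$. Put
$e_\sigma=\prod_ie_{\sigma_i}(t_i)$ and
$\ev_{\sigma,E}(t^c)=\prod_i\ev_{\sigma_i,E_i}(t_i^{c_i})$. When the $F_j$ are
monomials, the identity is the product of $r$ univariate identities. Since
both sides are multilinear in the $F_j$, this proves it for arbitrary
coefficients.
\end{proof}

\section{Some cheap powers}\label{sec:powers}

In this section the characteristic is a prime $p$. Given a trilinear form
$T(x,y,z)$, we want to compute $T(x^{[p]},y,z)$. We encode $x$ as a polynomial
$X$ in auxiliary variables. The exponents of $X^p$ are multiples of $p$, and
the gaps between them can store a part of the indices of $y$ and $z$. We then
write $X^p=X^{p-1}\times X$, and multiply one factor by $y$ and the other one
by $z$.

\begin{proposition}\label{prop:identity}
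Let $\KK$ be a field of characteristic $p$ with at least $p^2-p$ elements. Let
$a,b\in\NN$, let $n=p^{a+b}$, and let $N$ be a positive multiple of $n$. Define
\[M_1=\frac N{p^a}\,(p^2-p+1)^a(p^2-2p+2)^b
\quad\text{and}\quad
M_2=\frac N{p^b}\,p^a(2p-1)^b.\]
There exist linear forms $\alpha_\mu(x)$, $\beta_\mu(y)$ for $1\le\mu\le M_1$
and $\gamma_\nu(x)$, $\eta_\nu(z)$ for $1\le\nu\le M_2$ with the following
property. For every trilinear form $T$ on $\KK^n\times\KK^N\times\KK^N$, there
is a matrix $H\in\KK^{M_1\times M_2}$ such that, in $\KK[x,y,z]$,
\begin{equation}\label{eq:identity}
T(x^{[p]},y,z)=\sum_{\mu,\nu}H_{\mu\nu}\,
\alpha_\mu(x)^{p-1}\beta_\mu(y)\,\gamma_\nu(x)\,\eta_\nu(z).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Delta=\{0,\dots,p-1\}$. We index the variables as $x_{ij}$, $y_{i'k}$
and $z_{j'l}$, where
\[i,i'\in\Delta^a,\qquad j,j'\in\Delta^b,\qquad
1\le k\le N/p^a,\qquad 1\le l\le N/p^b.\]
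Let $t=(t_1,\dots,t_a)$ and $\tau=(\tau_1,\dots,\tau_b)$ be auxiliary
variables, and let
\[X=\sum_{i,j}x_{ij}\,t^i\tau^j,\qquad
Y_k=\sum_{i'}y_{i'k}\,t^{i'},\qquad
Z_l=\sum_{j'}z_{j'l}\,\tau^{j'}.\]
Since the characteristic is $p$,
\[X^pY_kZ_l=\sum_{i,j,i',j'}x_{ij}^p\,y_{i'k}\,z_{j'l}\;
t^{pi+i'}\tau^{pj+j'}.\]
By uniqueness of the expansion in base $p$, the monomials
$t^{pi+i'}\tau^{pj+j'}$ are pairwise distinct. We can thus define a linear
form $\lambda_{kl}$ on $\KK[t,\tau]$ that sends $t^{pi+i'}\tau^{pj+j'}$ to the
coefficient of $x_{ij}y_{i'k}z_{j'l}$ in $T$, and the other monomials to $0$.
After extending $\lambda_{kl}$ linearly over $\KK[x,y,z]$, we get
\begin{equation}\label{eq:split}
T(x^{[p]},y,z)=\sum_{k,l}\lambda_{kl}\bigl((X^{p-1}Y_k)\times(XZ_l)\bigr).
\end{equation}

We now interpolate the two factors separately. The product $X^{p-1}Y_k$ has
degree $(p-1)^2+(p-1)=p^2-p$ in each variable of $t$, and degree $(p-1)^2$ in
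each variable of $\tau$. Lemma~\ref{lem:interpolation}, applied to $p-1$
copies of $X$ and to $Y_k$, gives
\[X^{p-1}Y_k=\sum_{\sigma\in\Sigma}
\alpha_\sigma(x)^{p-1}\beta_{\sigma k}(y)\,e_\sigma,
\qquad|\Sigma|=(p^2-p+1)^a(p^2-2p+2)^b.\]
Here $\alpha_\sigma$ and $\beta_{\sigma k}$ are linear forms and
$e_\sigma\in\KK[t,\tau]$. The product $XZ_l$ has degree $p-1$ in each variable
of $t$, and degree $2p-2\le p^2-p$ in each variable of $\tau$. The same lemma
gives
\[XZ_l=\sum_{\rho\in\Sigma'}\gamma_\rho(x)\,\eta_{\rho l}(z)\,e'_\rho,
\qquad|\Sigma'|=p^a(2p-1)^b.\]
None of these objects depends on $T$. There are $M_1$ pairs $\mu=(\sigma,k)$
and $M_2$ pairs $\nu=(\rho,l)$. Substituting both expansions
in~\eqref{eq:split} yields~\eqref{eq:identity}, with
$H_{\mu\nu}=\lambda_{kl}(e_\sigma e'_\rho)$.
\end{proof}

For $p=2$, the proposition applies to every field. Taking $a=b=k$ and
$N=n=4^k$ gives
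\begin{equation}\label{eq:twelve}
M_1=M_2=12^k,
\end{equation}
to be compared with the $16^k$ products of a coordinate of $x$ by a coordinate
of $y$. For odd $p$ the two sides are not symmetric and have to be balanced.
Let
\begin{align*}
\kappa_1&=2-\log_p(p^2-p+1),\\
\kappa_2&=2-\log_p(2p-1),\\
\kappa_3&=\log_p(p^2-2p+2)-1.
\end{align*}
Then $0<\kappa_1$, $0<\kappa_2<1$ and $0\le\kappa_3$, the last inequality
being equivalent to $(p-1)(p-2)\ge0$. We define
\[\delta_p=\frac{\kappa_1\kappa_2}{\kappa_1+\kappa_2+\kappa_3}\in(0,1).\]
For instance $\delta_2=1-\log_43=0.2075\dots$ and $\delta_3=0.0996\dots$

\begin{corollary}\label{cor:balanced}
Let $\KK$ be as in Proposition~\ref{prop:identity}. For all $N\ge n\ge1$, every
trilinear form on $\KK^n\times\KK^N\times\KK^N$ satisfies an
identity~\eqref{eq:identity} in which $M_1$ and $M_2$ are
$O(Nn^{1-\delta_p})$.
\end{corollary}

\begin{proof}
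By adding variables, which are set to zero afterwards, we may assume that
$n=p^r$ and that $n$ divides $N$. This multiplies $n$ and $N$ by at most
$p+1$. For $a+b=r$, the values given by Proposition~\ref{prop:identity} are
\[M_1=Nn\,p^{-\kappa_1a+\kappa_3b}\quad\text{and}\quad M_2=Nn\,p^{-\kappa_2b}.\]
Let $\theta=\kappa_1/(\kappa_1+\kappa_2+\kappa_3)$, so that
$\delta_p=\kappa_2\theta=\kappa_1-(\kappa_1+\kappa_3)\theta$. Choose
$b=\lfloor\theta r\rfloor$. Then
\[-\kappa_1a+\kappa_3b=-\kappa_1r+(\kappa_1+\kappa_3)b\le-\delta_pr
\quad\text{and}\quad-\kappa_2b\le-\delta_pr+1.\]
Hence $M_1$ and $M_2$ are at most $pNn^{1-\delta_p}$.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $\FF$ be any field of characteristic $p$, and let $m\ge1$. Every
polynomial $P\in\FF[x_1,\dots,x_n]$ of degree at most $2m+1$ satisfies
\[L(P^p)=O(n^{m+1-\delta_p}).\]
\end{theorem}

\begin{proof}
The field $\FF$ has an extension $\KK$ of degree at most $2$ with at least
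$p^2$ elements. By Lemma~\ref{lem:extension}, it is enough to build the
circuit over $\KK$.

Let $\xi=(1,x_1,\dots,x_n)$, and let $w$ be the tuple of the
$N=\binom{n+m}m\ge n+1$ monomials of degree at most $m$. Each monomial of $P$
is the product of one entry of $\xi$ and two entries of $w$. Hence
$P=T(\xi,w,w)$ for some trilinear form $T$. If $T'$ is obtained by raising the
coefficients of $T$ to the power $p$, then
\[P^p=T'(\xi^{[p]},w^{[p]},w^{[p]}).\]
We compute $w$ and $w^{[p]}$ with at most $pN$ multiplications, and apply
Corollary~\ref{cor:balanced} to $T'$. The polynomials
\[A_\mu=\alpha_\mu(\xi)^{p-1}\beta_\mu(w^{[p]})
\quad\text{and}\quad B_\nu=\gamma_\nu(\xi)\,\eta_\nu(w^{[p]})\]
cost $(p-1)M_1+M_2$ multiplications. Since linear combinations are free,
$M_2$ further multiplications give
$P^p=\sum_\nu B_\nu\times\bigl(\sum_\mu H_{\mu\nu}A_\mu\bigr)$. The total is
$O(Nn^{1-\delta_p})$, and $N=O(n^m)$.
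\end{proof}

\section{Obstructions to cheap roots}\label{sec:obstructions}

We now show that the saving of Theorem~\ref{thm:upper} cannot be transferred
from $P^p$ to $P$. Section~\ref{sec:necessary} describes the forms of odd
degree that have a cheap circuit, and Section~\ref{sec:counting} shows that
there are few of them. Both arguments are valid in any characteristic. We fix
$m\ge1$ and $d=2m+1$.

\subsection{A necessary condition}\label{sec:necessary}

As in the depth reduction of circuits~\cite{VSBR83}, we look at the products
where the degree first exceeds $d/2$. Let
\[\Pi=\{(a,b):1\le a,b\le m,\ a+b>m\}.\]
This set has $m(m+1)/2$ elements, and $1\le d-a-b\le m$ for each of them.

\begin{lemma}\label{lem:three}
Let $P$ be computed by a circuit over a field $\KK$ with $s$ multiplications.
Then
\begin{equation}\label{eq:three}
P^{(d)}=\sum_{j=1}^s\sum_{(a,b)\in\Pi}A_{jab}\,B_{jab}\,C_{jab},
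\end{equation}
where $A_{jab}$, $B_{jab}$ and $C_{jab}$ are forms over $\KK$ of degrees $a$,
$b$ and $d-a-b$. If $\KK$ is infinite and $\deg P\le d$, the same holds for
circuits with divisions.
\end{lemma}

\begin{proof}
We use the notation of Definition~\ref{def:circuit}. Let $\I$ be the ideal of
$\KK[x]$ generated by the forms $u_j^{(a)}v_j^{(b)}$ for $j\le s$ and
$(a,b)\in\Pi$. We claim that $f^{(k)}\in\I$ for all $f\in V_j$ and all $k>m$.
This is clear for $j=0$. Assume it for $j-1$, and consider
\[h_j^{(k)}=\sum_{a+b=k}u_j^{(a)}v_j^{(b)}\qquad(k>m).\]
A term with $a>m$ or $b>m$ lies in $\I$ by the induction hypothesis. In any
other term $(a,b)\in\Pi$, so the term is a generator. This proves the claim.
In particular $P^{(d)}\in\I$, and taking the components of degree $d$ in an
expression of $P^{(d)}$ gives~\eqref{eq:three}.

Suppose now that there are divisions. As $\KK$ is infinite, there is a point
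of $\KK^n$ where all the $h_j$ are defined and no divisor $v_j$ vanishes. We
move this point to the origin. This does not change $P^{(d)}$ since
$\deg P\le d$, and all the $h_j$ become power series. For a step
$h_j=u_j/v_j$, we take the forms $h_j^{(a)}v_j^{(b)}$ as generators of $\I$
instead of the $u_j^{(a)}v_j^{(b)}$. We have $v_j^{(0)}\neq0$ and
\[v_j^{(0)}h_j^{(k)}=u_j^{(k)}-\sum_{b=1}^kh_j^{(k-b)}v_j^{(b)}.\]
The same case distinction, with an additional induction on $k$, shows that
$h_j^{(k)}\in\I$ for $k>m$. We conclude as before.
\end{proof}

For $m=1$, the lemma says that a cubic form $P$ is a sum of $L(P)$ products of
three linear forms.

\subsection{Forms with coefficients $0$ and $1$}\label{sec:counting}

A dimension count would suffice over an infinite field. To cover all fields at
once, we bound the number of points with coordinates $0$ and $1$ on a
parametrized variety, in the spirit of~\cite{Sch78}.

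\begin{lemma}\label{lem:count}
Let $\Psi=(\Psi_1,\dots,\Psi_D)$ be polynomials over $\FF$ of degree at most
$3$ in $k\le D/6$ variables. Let $S$ be the set of the points of $\{0,1\}^D$
that are zeros of every $Q\in\FF[c_1,\dots,c_D]$ such that $Q\circ\Psi$ is the
zero polynomial. Then $|S|\le2^{19D/20}$.
\end{lemma}

\begin{proof}
For $\sigma\in S$, let $Q_\sigma$ be the multilinear polynomial equal to $1$
at $\sigma$ and to $0$ on the rest of $\{0,1\}^D$. If
$\sum_\sigma\lambda_\sigma Q_\sigma\circ\Psi=0$, then
$\sum_\sigma\lambda_\sigma Q_\sigma$ vanishes on $S$, so each
$\lambda_\sigma$ is zero. The polynomials $Q_\sigma\circ\Psi$ are thus
linearly independent. They have $k$ variables and degree at most $3D$, whence
$|S|\le\binom{3D+k}k$. This is $1$ if $k=0$. Otherwise, since
$(1+3D/k)^k$ increases with $k$,
\[\binom{3D+k}k\le\mathrm e^k\Bigl(1+\frac{3D}k\Bigr)^k
\le(19\,\mathrm e)^{D/6}.\]
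It remains to note that $19\,\mathrm e<51.7<2^{5.7}$.
\end{proof}

We say that a circuit over $\FF(\varepsilon)$ \emph{approximates}
$P\in\FF[x]$ if it computes some polynomial $P+\varepsilon G$, where the
coefficients of $G$ have no pole at $\varepsilon=0$.

\begin{proposition}\label{prop:lower}
Let $\FF$ be any field, and let $D=\binom{n+d-1}d$ be the number of monomials
of degree $d$. For all but a fraction $2^{-D/20}$ of the forms
$P\in\FF[x_1,\dots,x_n]$ of degree $d$ with coefficients in $\{0,1\}$,
\[L(P)>\frac{D}{9m(m+1)\binom{n+m-1}m}=\Omega(n^{m+1}).\]
For these forms, the bound also holds for circuits with divisions over any
extension of $\FF$, and for circuits that approximate $P$.
\end{proposition}

\begin{proof}
Let $s$ be the integer part of the stated bound. Consider the coefficients of
the forms $A_{jab}$, $B_{jab}$ and $C_{jab}$ as variables. Their number is at
most
\[3s\cdot\frac{m(m+1)}2\binom{n+m-1}m\le\frac D6.\]
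The $D$ coefficients of the right-hand side of~\eqref{eq:three} form a tuple
$\Psi$ of cubic polynomials in these variables. We identify a form with the
vector of its coefficients. By Lemma~\ref{lem:count}, it suffices to show that
if $P$ has a circuit of one of the stated kinds with at most $s$
multiplications, then $Q(P)=0$ for every $Q$ such that $Q\circ\Psi=0$.

If $P$ is computed with divisions over an extension $\KK$, we may enlarge
$\KK$ to an infinite field. By Lemma~\ref{lem:three}, $P$ is a value of $\Psi$
over $\KK$, and so $Q(P)=0$. If a circuit computes $P+\varepsilon G$, then
$P+\varepsilon G^{(d)}$ is a value of $\Psi$ over $\FF(\varepsilon)$. Hence
$Q(P+\varepsilon G^{(d)})=0$, and we set $\varepsilon=0$.
\end{proof}

\subsection{The gap}

Theorem~\ref{thm:upper} and Proposition~\ref{prop:lower} together give our
first main result.

\begin{theorem}\label{thm:gap}
Let $\FF$ be any field of characteristic $p>0$, and let $m\ge1$. For all but
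an exponentially small fraction of the forms $P\in\FF[x_1,\dots,x_n]$ of
degree $2m+1$ with coefficients in $\{0,1\}$,
\[L(P^p)=O(n^{m+1-\delta_p})\quad\text{and}\quad L(P)=\Omega(n^{m+1}).\]
The lower bound remains true with divisions and field extensions, and for
approximations of $P$.\qed
\end{theorem}

In characteristic $2$ for instance, almost all cubic forms satisfy
\[L(P^2)=O(n^{\log_412})\quad\text{and}\quad L(P)>\frac{(n+1)(n+2)}{108},\]
so that $L(P)=\Omega\bigl(L(P^2)^{1.115}\bigr)$. Approximation is the tool
that handles factors of large multiplicity in characteristic
$0$~\cite{Bur04}. The theorem shows that it does not close the present gap.

Testing a value can also be cheaper than computing it. The equation $x_0=P(x)$
is equivalent to $x_0^p=P(x)^p$, so for a cubic form it can be tested with
$O(n^{2-\delta_p})$ multiplications.

\section{Finite fields}\label{sec:finite}

Over a small finite field, $p$-th roots of the inputs are inexpensive.
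Identity~\eqref{eq:identity} then becomes an algorithm for $T$ itself. In this
section, $\FF$ has $q$ elements and characteristic $p$.

\subsection{Preliminary results}

The \emph{rank} of a bilinear map $\Phi\colon\FF^n\times\FF^n\to\FF^n$ is the
least $R$ such that $\Phi(x,y)=\sum_{j=1}^Rf_j(x)g_j(y)w_j$, for some linear
forms $f_j$, $g_j$ and some vectors $w_j$. We recall the bounds given by
counting.

\begin{lemma}\label{lem:rank}
All but a fraction $q^{-n}$ of the bilinear maps
$\FF^n\times\FF^n\to\FF^n$ have rank at least $n^2/3$. A quadratic circuit
that evaluates a map of rank at least $n^2/3$ has at least $n^2/6$
multiplications.
\end{lemma}

\begin{proof}
There are $q^{n^3}$ bilinear maps, and at most $q^{3nR}$ of them have rank at
most $R$. If $R<n^2/3$ is an integer, then $3nR\le n^3-n$.

For the second statement, consider the linear operator that sends a function
$F(x,y)$ to $F(x,y)-F(x,0)-F(0,y)+F(0,0)$. It fixes the bilinear functions and
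kills the affine ones. It sends a product of affine functions
\[\bigl(c+f(x)+g(y)\bigr)\bigl(c'+f'(x)+g'(y)\bigr)\]
to $f(x)g'(y)+f'(x)g(y)$. Thus a bilinear map evaluated by a quadratic circuit
with $s$ multiplications has rank at most $2s$.
\end{proof}

For general circuits, counting gives much less, because each operand may
involve all the earlier products.

\begin{lemma}\label{lem:general}
Some bilinear maps $\FF^n\times\FF^n\to\FF^n$ cannot be evaluated with fewer
than $n^{3/2}/\sqrt2-O(n)$ multiplications.
\end{lemma}

\begin{proof}
A circuit with $2n$ inputs, $n$ outputs and $s$ multiplications is described
by $2s+n$ linear combinations of at most $s+2n+1$ terms. If $s$
multiplications always suffice, then $(2s+n)(s+2n+1)\ge n^3$.
\end{proof}

\subsection{An algorithm for bilinear maps}

Let $\Phi=(\Phi_1,\dots,\Phi_n)$ be a bilinear map, and let $\KK$ be an
extension of $\FF$ of degree at most $2$ with at least $p^2-p$ elements. We
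apply Corollary~\ref{cor:balanced}, with $N=n$, to the trilinear form
$T(x,y,z)=\sum_kz_k\Phi_k(x,y)$. Let $\eta_{\nu k}$ be the coefficient of
$z_k$ in $\eta_\nu$. Algorithm~\ref{algo:evaluate} depends on $\Phi$ only
through the constant matrix $H$.

\begin{algorithm2e}[htbp]
\DontPrintSemicolon
\caption{$\textsc{Evaluate}_\Phi(x,y)$}
\label{algo:evaluate}
\KwIn{Two vectors $x,y\in\FF^n$}
\KwOut{The vector $\Phi(x,y)$}
\BlankLine
$\xi_i\gets x_i^{q/p}$ for $1\le i\le n$\;\label{line:root}
$A_\mu\gets\alpha_\mu(\xi)^{p-1}\times\beta_\mu(y)$ for $1\le\mu\le M_1$\;
$C_\nu\gets\gamma_\nu(\xi)\times\sum_\mu H_{\mu\nu}A_\mu$ for $1\le\nu\le M_2$\;
\Return $\bigl(\sum_\nu\eta_{\nu k}C_\nu\bigr)_{1\le k\le n}$\;
\end{algorithm2e}

\begin{theorem}\label{thm:bilinear}
Every bilinear map $\FF^n\times\FF^n\to\FF^n$ is evaluated by a circuit over
$\FF$ with
\[O(n^{2-\delta_p}+n\log q)\]
multiplications. If $\FF=\FF_2$ and $n\le4^k$, then $2\cdot12^k$
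multiplications suffice, arranged in two layers.
\end{theorem}

\begin{proof}
Compare the coefficients of the variables $z_1,\dots,z_n$ on both sides
of~\eqref{eq:identity}. This shows that the last three lines of
Algorithm~\ref{algo:evaluate}, run on indeterminates $\xi$ and $y$, compute the
polynomial map $\Phi(\xi^{[p]},y)$. They use $(p-1)M_1+M_2=O(n^{2-\delta_p})$
multiplications over $\KK$. The result has its coefficients in $\FF$, so by
Lemma~\ref{lem:extension} it can be computed over $\FF$ at no more than four
times this cost.

The first line takes $O(n\log q)$ multiplications by repeated squaring. For
$x\in\FF^n$, it gives $\xi_i^p=x_i^q=x_i$. The output is therefore
$\Phi(x,y)$.

If $\FF=\FF_2$, we can take $\KK=\FF$, and $\xi=x$. The two layers are formed
by the $A_\mu$ and by the $C_\nu$, and their sizes are given
by~\eqref{eq:twelve}.
\end{proof}

Setting $y=x$ gives the same bounds for every system of $n$ quadratic forms in
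$n$ variables. Conversely, a bilinear map is a system of $n$ quadratic forms
in $2n$ variables. With Lemma~\ref{lem:rank}, we obtain a negative answer to
the problem of~\cite[Section~4]{BF18}.

\begin{corollary}\label{cor:strassen}
Over every finite field, there are systems of quadratic forms for which no
quadratic circuit is optimal. More precisely, for fixed $\FF$ and for almost
every bilinear map $\FF^n\times\FF^n\to\FF^n$, both the rank and the cost of
the best quadratic circuit exceed the cost of the best circuit by a factor
$\Omega(n^{\delta_p})$.\qed
\end{corollary}

The field need not be small. For fixed $p$, the ratio is unbounded as long as
$q=2^{o(n)}$.

\subsection{An example}

Let $\FF=\FF_2$. For $n=4^7$, every bilinear map can be evaluated with
$2\cdot12^7=71\,663\,616$ AND gates, and almost all of them have rank greater
than $89\,000\,000$. For $n=4^9$, we have
\[2\cdot12^9<1.04\cdot10^{10}\quad\text{and}\quad n^2/6>1.14\cdot10^{10}.\]
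In this dimension, Algorithm~\ref{algo:evaluate} beats all quadratic circuits
for almost every map. None of its intermediate results has degree more than
three.

\subsection{Cubic phase gates}

A polynomial $f\in\FF_2[x_1,\dots,x_n]$ of degree at most $3$ defines a
unitary operator $U_f\colon|x\rangle\mapsto(-1)^{f(x)}|x\rangle$ on $n$
qubits. One usually measures a quantum circuit for $U_f$ by its number of
gates $\mathsf T=\operatorname{diag}(1,\zeta)$, where $\zeta=\exp(i\pi/4)$.
The NOT, CNOT, $\mathsf S=\mathsf T^2$ and Hadamard gates are free. We allow
ancillas that start and end in the state $|0\rangle$. Without Hadamard gates,
the worst-case cost is known to be quadratic~\cite{AM19,Van24}. We recall the
lower bound below, and show that Hadamard gates reduce the exponent.

\begin{corollary}
Every $U_f$ can be implemented exactly with $O(n^{\log_412})$ gates
$\mathsf T$. For almost every $f$, an implementation without Hadamard gates
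requires $n^2/6-O(n)$ of them.
\end{corollary}

\begin{proof}
The polynomials $f$ and $f^2$ define the same function. By
Theorem~\ref{thm:upper}, it can be evaluated with $s=O(n^{\log_412})$ AND
gates. We compute $f(x)$ into an ancilla using $s$ Toffoli gates, apply
$\mathsf S^2$ to this ancilla, and undo the computation. Each Toffoli gate
costs seven gates $\mathsf T$ when Hadamard gates are
available~\cite[Section~4.3]{NC00}.

A circuit without Hadamard gates multiplies a basis state by
$\zeta^{\varphi(x)}$, where $\varphi=\sum_{j=1}^r\ell_j+2\sum_j\ell'_j$. Here
$r$ is the number of gates $\mathsf T$, and the $\ell_j$ and $\ell'_j$ are
affine Boolean functions of $x$, seen as integers. The parity of the variables
in a set $I$ equals
$\sum_{\emptyset\ne J\subseteq I}(-2)^{|J|-1}\prod_{i\in J}x_i$. Hence the
terms $2\ell'_j$ contribute no cubic monomial modulo $8$. If the circuit
implements $U_f$, then $\varphi-4f$ is constant modulo $8$. By uniqueness of
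the multilinear expansion, the cubic part of $f$ is determined by the sets of
variables of $\ell_1,\dots,\ell_r$. There are $2^{nr}$ choices for these sets,
against $2^{\binom n3}$ cubic parts.
\end{proof}

\section{A result for all fields: which roots are cheap}\label{sec:free}

Theorem~\ref{thm:gap} identifies the exact range of validity of Kaltofen's
theorem in the nonscalar model. The implication $(i)\Rightarrow(ii)$ below is
his result~\cite{Kal86}. We include its short proof, to cover our cost measure
and all fields.

\begin{theorem}
Let $\FF$ be any field and let $e\ge1$ be an integer. The following are
equivalent:
\begin{itemize}
\item[$(i)$] $e\ne0$ in $\FF$;
\item[$(ii)$] for each $d\ge1$, there is a constant $C$ such that
$L(P)\le C\,L(P^e)$ for all polynomials $P$ over $\FF$ of degree at most $d$,
in any number of variables;
\item[$(iii)$] there is a constant $C$ such that $L(P)\le C\,L(P^e)$ for all
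cubic forms $P$ over $\FF$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume $(i)$, and let $s=L(P^e)$. If $s=0$, then $P$ is affine and $L(P)=0$.
Suppose that $s\ge1$, so that $P\neq0$. By Lemma~\ref{lem:extension}, we may
replace $\FF$ by an extension of degree at most $d$ that has more than $d$
elements. Then $P$ does not vanish on the whole of $\FF^n$. After a
translation and a scaling, $P^{(0)}=1$. The components of degree at most $d$
of $Q=P^e$ can be computed with $d^2s$ multiplications, by splitting each
operand of the circuit into its components. For $1\le k\le d$,
\[Q^{(k)}=eP^{(k)}+G_k(P^{(1)},\dots,P^{(k-1)}),\]
where the polynomial $G_k$ only depends on $k$ and $e$. As $e$ is invertible,
we obtain $P^{(1)},\dots,P^{(d)}$ successively, with a number of additional
multiplications that only depends on $d$ and $e$. This proves $(ii)$, and
$(iii)$ is a special case of $(ii)$.

If $(i)$ fails, then $\FF$ has a characteristic $p$ that divides $e$. Then
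$L(P^e)\le L(P^p)+e/p$, and Theorem~\ref{thm:gap} with $m=1$ shows that
$(iii)$ fails.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

In characteristic $p$, a variable that occurs through its $p$-th power can be
shared between the two operands of a product. This saves a power of $n$ in the
number of multiplications. As a result, a polynomial can be polynomially
harder than its $p$-th power, and tensor rank does not measure the
multiplicative complexity of bilinear maps over a finite field.

We have not determined the exact size of these gaps. Over $\FF_2$,
Lemma~\ref{lem:general} and Theorem~\ref{thm:bilinear} place the worst-case
exponent for bilinear maps between $3/2$ and $\log_412$.

\begin{question}
Can every bilinear map $\FF_2^n\times\FF_2^n\to\FF_2^n$ be evaluated with
$n^{3/2+o(1)}$ AND gates?
\end{question}

Our constant $\delta_p$ is equivalent to $1/(2p\ln p)$ for large $p$, and we do
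not know whether the saving in the exponent has to tend to zero. It would also
be interesting to obtain a gap for an explicit map. Matrix multiplication is a
natural candidate: by Corollary~\ref{cor:strassen}, there is no general
principle that forces its Boolean exponent over $\FF_2$ to equal the exponent
of its rank.

Finally, the closure of $\mathsf{VP}$ under $p$-th roots remains open.
Theorem~\ref{thm:gap} restricts the form that a positive answer can take. In
characteristic $0$, root extraction replaces each multiplication by a gadget
whose size only depends on the degree. No such procedure exists in
characteristic $p$, even for cubic forms.

\end{document}
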